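\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pb}{\overline{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wopt}{W_{\mathsf{opt}}}
\newcommand{\Won}{W_{\mathsf{online}}}
\newcommand{\PPM}{\mathrm{PPM}_{\Phi}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Online Combinatorial Auctions with Arbitrary Convex Supply Costs:\\ The Optimal Competitive Ratio Is a Doob Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

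\begin{abstract}
A provider sells bundles of $K$ resources to customers who arrive online, and pays a convex cost for the total amount sold. For separable, differentiable and strictly convex costs, Tan, Leon-Garcia, Wu and Tsang characterized the optimal competitive ratio for social welfare by boundary value problems. We determine the optimal ratio for every closed, nondecreasing, convex cost. The cost may couple the resources arbitrarily and may include any convex packing constraint. The ratio equals the best constant in Doob's maximal inequality for the conjugate of the cost, where the maximum of a vector martingale is taken coordinate by coordinate. A deterministic posted-price mechanism attains this ratio with an explicit error that is linear in the bundle size, and no randomized algorithm does better. The result extends to arbitrary bundle sets and valuation bounds. For separable costs the ratio is the constant of a Hardy inequality. For coupled costs that are homogeneous of degree two, it is at most $4K$ and can be of order $K^{2/3}$, compared with $4$ in the separable case.
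\end{abstract}

\section{Introduction}

The cost of serving a set of customers is often not a sum of costs of individual resources. A data center may be billed for its peak load, several services may draw on one power supply, and the feasible allocations of a network may form a complicated polytope. In each case the marginal cost of one resource depends on the use of the others. It may even fall as that use grows.

We study online combinatorial auctions with such joint costs. Customers arrive in an arbitrary order, each receives at most one bundle, and decisions are final. The objective is the total valuation of the allocated bundles minus the supply cost.

When the cost is separable, each resource can be priced by a function of its own utilization, and the best such function solves an ordinary differential equation. This is the main theorem of Tan, Leon-Garcia, Wu and Tsang \cite{Tan}. The method does not carry over to joint costs, because the adversary chooses the path along which the utilization vector grows, and the right price depends on that path. We replace the differential equation by a martingale inequality, which is necessary and sufficient for every convex cost.

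\subsection{Related Work}

Blum et al.\ \cite{Blum} introduced online combinatorial auctions with production costs. Huang and Kim \cite{HK} characterized the optimal ratio for separable costs without capacities by a differential equation, and found the value $s^{s/(s-1)}$ for the cost $y^s$. Tan et al.\ \cite{Tan} added capacity limits and an upper bound on valuations, and \cite{Tan2} treats one resource with valuations bounded on both sides. Recently Sang, Sun and Tan \cite{Sang} described the family of optimal pricing rules for smooth costs of bounded elasticity as the solutions of a nonlinear eigenvalue problem. In all of these works the cost is separable.

For non-separable costs, Chan, Huang and Kang \cite{CHK} (see also \cite{Azar}) gave an $O(\tau)$-competitive algorithm for convex polynomials of degree $\tau$ with nonnegative coefficients. Ray et al.\ \cite{Ray} sharpened this bound to match the lower bound of \cite{HK}, and optimized surrogate functions for other costs with a monotone gradient. Kesselheim, Molinaro and Singla \cite{KMS} treated packing constraints whose norm can be approximated by a norm with a supermodular power. They asked whether polylogarithmic ratios are possible for all downward-closed constraints. To our knowledge, no characterization of the optimal ratio for a general joint cost was known.

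The work closest to ours in technique is that of Kesselheim, Molinaro, Patton and Singla \cite{KMPS}. Through the minimax theorem, they derive upper bounds for fractional set cover and load balancing from bounds on the coordinatewise maximum of a vector martingale. The same maximum appears here for a different problem, and we show that it gives the exact ratio.

Our mechanism uses Burkholder's method of attaching an extremal function to a martingale inequality \cite{Burk,BN}. Foster, Rakhlin and Sridharan \cite{FRS} used that method in online learning, and \cite{KMPS} mention it as a precedent for extracting concrete algorithms. The primal-dual accounting follows \cite{HK,Tan}. Martingales are a classical source of hard instances in optimal stopping \cite{HillKertz}.

\subsection{Major Contributions}

Our main result, Theorem \ref{thm:main}, identifies the optimal competitive ratio for every closed, nondecreasing, convex cost. Compared with Theorem 1 of \cite{Tan}, it needs no separability, differentiability or strict convexity, and the bound on valuations may be infinite. Its lower bound covers randomized algorithms, and its upper bound is an explicit inequality for bundles of positive size. For divisible bundles there is no error term (Corollary \ref{cor:frac}).

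We then apply the theorem in three ways. For separable costs it gives a variational formula for the ratio (Corollary \ref{cor:hardy}). For homogeneous costs it shows that coupling can cost a power of $K$ (Theorem \ref{thm:norm}), and the same construction answers the question of \cite{KMS} negatively. Finally, it gives the optimal ratio for arbitrary bundle sets and valuation bounds (Theorem \ref{thm:general}), which leads to a correction of the multi-period theorem of \cite{Tan}.

\section{The Basic Resource Allocation Model}

Vectors are compared coordinatewise, and $\vee,\wedge$ denote the coordinatewise maximum and minimum. We write $e_k$ for the $k$-th unit vector and $\one$ for the all-ones vector.

\subsection{The Basic Model}

There are $K$ resources and a cost function $F:\R_+^K\to[0,\infty]$. The value $\infty$ marks infeasible allocations. A finite set $\cB$ of bundles is given, and bundle $b$ is a vector $r^b\in\R_+^K$. The empty bundle belongs to $\cB$. Customer $n$ has a valuation $v_n^b$ for each bundle, equal to zero for the empty one, and must be served on arrival. The offline optimum is
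\begin{equation}\label{eq:opt}
\Wopt=\max\Big\{\sum_{n,b}v_n^bx_n^b-F\Big(\sum_{n,b}r^bx_n^b\Big)\ :\ x_n^b\in\{0,1\},\ \sum_b x_n^b\le1\Big\}.
\end{equation}
We write $\Won$ for the value of the same objective under an online algorithm. The model of \cite{Tan} is the case in which $F(y)=\sum_kf(y_k)$ on $[0,1]^K$ and $F=\infty$ elsewhere.

\subsection{Assumptions}

\begin{assumption}\label{as:cost}
$F$ is convex, lower semicontinuous and nondecreasing, $F(0)=0$, and $F(\rho\one)<\infty$ for some $\rho>0$.
\end{assumption}

The last condition only says that every resource can be supplied in some positive amount.

\begin{assumption}\label{as:small}
Every bundle lies in $[0,\eps]^K$, and $\cB$ contains the bundles $\eps e_1,\dots,\eps e_K$.
\end{assumption}

\begin{assumption}\label{as:bound}
There is a known vector $\pb\in(0,\infty]^K$ such that $v_n^b\le\pb_kr_k^b$ whenever $r_k^b>0$.
\end{assumption}

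Assumption \ref{as:bound} is the valuation bound of \cite{Tan}, and it is void if all $\pb_k=\infty$. The bundles $\eps e_k$ are used only in the lower bound. Section \ref{sec:ext} treats bundle sets without them, as well as other valuation bounds.

\subsection{Competitive Analysis}

The setup is $\cS=(F,\pb)$. As in \cite{Tan}, we study the regime of small bundles.

\begin{definition}
A ratio $\alpha\ge1$ is achievable if there is a function $\eta(\eps)\to0$ with the following property. For every small $\eps$ and every $\cB$ as in Assumption \ref{as:small}, some randomized online algorithm satisfies
\[
\E\,\Won\ge\big(1/\alpha-\eta(\eps)\big)\Wopt-\eta(\eps)
\]
on every instance. The optimal competitive ratio $\alpha_*(\cS)\in[1,\infty]$ is the infimum of the achievable ratios.
\end{definition}

Some error term is needed when bundles are indivisible. For example, let $F(y)=y^2$. A deterministic algorithm with a finite ratio and no error term must sell $\eps$ units to a first customer whose valuation barely exceeds $\eps^2$. It then gains nothing from a second customer with valuation $3\eps^2$.

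The conjugate of the cost is
\[
G(m)=\sup_{y\ge0}\ \{m\cdot y-F(y)\},\qquad m\in\R_+^K .
\]
It is the welfare available when demand is unlimited at unit valuations $m$. The function $G$ is convex, nondecreasing and lower semicontinuous, and $G(0)=0$.

Let $\cM$ be the set of $\R_+^K$-valued martingales $M=(M_0,\dots,M_T)$ on finite probability spaces such that $M_0$ is deterministic and $\E\,G(M_T)<\infty$. The length $T$ is arbitrary. Put
\[
M^*=M_0\vee M_1\vee\dots\vee M_T .
\]
Different coordinates of $M^*$ may be attained at different times.

\begin{definition}
The Doob constant $D(\cS)\in[1,\infty]$ is the least $\alpha\ge1$ such that
\begin{equation}\label{eq:doob}
\E\,G(M^*\wedge\pb)\ \le\ \alpha\,\E\,G(M_T)\qquad\text{for all }M\in\cM .
\end{equation}
It is $\infty$ if there is no such $\alpha$.
\end{definition}

\section{The Posted-Price Mechanism and Structural Results}

\subsection{How $\PPM$ Works}

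Fix $\alpha\in[1,\infty)$. For $z,p\in\R_+^K$ with $p\le\pb$, define
\begin{align}
V(M;z,p)&=M_0\cdot z+\E\Big[\tfrac1\alpha\,G\big(p\vee(M^*\wedge\pb)\big)-G(M_T)\Big],\label{eq:V}\\
\Phi(z,p)&=\sup_{M\in\cM}V(M;z,p).\label{eq:Phi}
\end{align}
The potential $\Phi$ takes the place of the pricing function of \cite{Tan}. It is convex in $z$. The mechanism maintains a price vector $p$ and a vector $z$ of booked utilization, which closely follows the amount actually sold.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textbf{Mechanism $\PPM$.} Set $\delta=\eps/\rho$ and $z=p=0$. When a customer arrives:
\begin{enumerate}
\item Post the unit prices $p$. Withdraw every bundle that uses a resource $k$ with $p_k=\pb_k$.
\item The customer takes a utility-maximizing bundle $r$ among those on offer, possibly the empty one, and pays $p\cdot r$.
\item For each $k$ with $r_k>0$ in turn, perform the following \emph{update}. Let $q=r_k/(1-\delta)$ and $\psi(t)=\Phi(z+te_k,p)$. Let $t$ maximize $\pb_kt-\psi(t)$ over $[0,q]$, with $t=q$ if $\pb_k=\infty$. Set
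\[
z\leftarrow z+te_k,\qquad p_k\leftarrow\max\big\{p_k,\ \min\{\pb_k,\psi'_+(t)\}\big\},
\]
where $\psi'_+\in[0,\infty]$ is the right derivative.
\end{enumerate}
\end{minipage}}
\medskip

The mechanism is deterministic and never asks for valuations, so it is incentive compatible. Prices never decrease, and a price changes only when its own resource is bought.

\subsection{Conditions for $\alpha$-Competitiveness}

\begin{theorem}\label{thm:main}
Let Assumptions \ref{as:cost}--\ref{as:bound} hold, and let $1\le\alpha<\infty$.
\begin{itemize}
\item \textbf{Sufficiency.} If \eqref{eq:doob} holds and $\eps\le\rho/(2\alpha)$, then $\PPM$ is well defined, its allocation is always feasible, and on every instance
\begin{equation}\label{eq:guarantee}
\Won\ \ge\ \Big(\frac1\alpha-\frac{2\eps}{\rho}\Big)\Wopt-\frac{2\eps}{\rho}F(\rho\one).
\end{equation}
This remains true if $\Wopt$ is replaced by the optimum of the fractional relaxation of \eqref{eq:opt}.
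\item \textbf{Necessity.} If \eqref{eq:doob} fails, then there are $\gamma,\Lambda,\eps_0>0$ such that, for every $\eps\le\eps_0$, every randomized online algorithm has an instance with
\[
\Wopt\le\Lambda\qquad\text{and}\qquad\E\,\Won\le\Wopt/\alpha-\gamma .
\]
This holds even if the algorithm sees the valuations and may allocate fractionally.
\end{itemize}
Consequently $\alpha_*(\cS)=D(\cS)$, and $\PPM$ attains this ratio whenever it is finite.
\end{theorem}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

(\textbf{Intuition of Theorem \ref{thm:main}}) Suppose that at time $t$ there is ample demand for each resource at the unit valuations $M_t\wedge\pb$. In hindsight, each resource can be sold at its own best moment, which yields $G(M^*\wedge\pb)$. An online algorithm gains nothing from timing its sales against a martingale, so it earns at most $\E\,G(M_T)$. This explains necessity.

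Sufficiency says that these instances are the hardest ones, even though customers may have arbitrary preferences over bundles. One can read $\Phi(z,p)$ as the revenue that the provider must already hold in state $(z,p)$ to withstand every martingale continuation. The key step, Lemma \ref{lem:raise}, is that a price can be raised to the corresponding partial derivative of $\Phi$ without increasing $\Phi$. So prices can always keep up with the growth of the potential, and the payments cover that growth.

\subsection{Structural Consequences}

By Theorem \ref{thm:main}, randomization, access to the valuations, and nonlinear or decreasing prices do not improve the optimal ratio for any convex cost. If bundles are divisible, as in the packing models of \cite{CHK,Sang}, the restriction on their size and the error term both disappear.

\begin{corollary}\label{cor:frac}
Suppose that $x_n^b\in[0,1]$ is allowed both online and offline. Let $\cB$ be any finite set of bundles that contains a positive multiple of each $e_k$, and let Assumptions \ref{as:cost} and \ref{as:bound} hold. If $D(\cS)<\infty$, then a deterministic online algorithm satisfies $\Won\ge\Wopt/D(\cS)$ on every instance. No randomized algorithm has a ratio below $D(\cS)$.
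\end{corollary}
\begin{proof}
See Appendix \ref{app:frac}.
\end{proof}

\section{Case Studies}

\subsection{Separable Costs}

Let $f$ be a cost for one resource, with any capacity limit included, and let $g$ be its conjugate. For a function $h$ on $(0,1]$ write $\bar h(u)=\frac1u\int_0^uh$. For $P\in(0,\infty]$, let $H(f,P)$ be the least $\alpha\ge1$ such that
\begin{equation}\label{eq:hardy}
\int_0^1g\big(\bar h(u)\big)\,du\ \le\ \alpha\int_0^1g\big(h(u)\big)\,du
\end{equation}
for all nonincreasing step functions $h$ with finite values in $[0,P]$.

\begin{corollary}\label{cor:hardy}
If $F(y)=\sum_kf_k(y_k)$, then $\alpha_*(\cS)=\max_kH(f_k,\pb_k)$.
\end{corollary}
\begin{proof}
See Appendix \ref{app:hardy}.
\end{proof}

Thus the quantity that \cite{Tan} describe through the solvability of boundary value problems is the best constant in a Hardy inequality. The formula needs no distinction between their low- and high-uncertainty cases, and it applies equally to nonsmooth costs.

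For $f(y)=ay^s$ without a capacity limit, $g(m)$ is a multiple of $m^{s'}$, where $s'=s/(s-1)$. Then \eqref{eq:hardy} is Hardy's classical inequality, whose sharp constant is $(s'/(s'-1))^{s'}=s^{s/(s-1)}$. This recovers the ratio of \cite{HK}.

\subsection{Powers of Norms}

Call a norm on $\R^K$ absolute if it is invariant under sign changes of the coordinates. Let $F(y)=\|y\|^s/s$ for such a norm, with $s>1$. Then $G(m)=\|m\|_*^{s'}/s'$, where $\|\cdot\|_*$ is the dual norm. Each martingale in $\cM$ is bounded and can be scaled down, so the bound $\pb$ plays no role and
\begin{equation}\label{eq:lattice}
\alpha_*(\cS)=\sup_{M\in\cM,\ M\neq0}\ \frac{\E\|M^*\|_*^{s'}}{\E\|M_T\|_*^{s'}} .
\end{equation}
This is the $s'$-th power of the norm of the lattice maximal operator of harmonic analysis. That operator is bounded on $L^{s'}(X)$ for every UMD Banach function space $X$, by work of Bourgain and Rubio de Francia; see \cite{VY} for general martingales. Hence, for example, the mixed norms $\ell_a(\ell_b)$ with fixed $1<a,b<\infty$ have a ratio bounded independently of $K$. General norms behave differently.

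\begin{theorem}\label{thm:norm}
Let $n=\lfloor K^{1/3}\rfloor$.
\begin{enumerate}
\item There is an absolute norm on $\R^K$ such that, for all $s>1$ and all $\pb$, the cost $\|y\|^s/s$ has $\alpha_*(\cS)\ge(n/10)^{s/(s-1)}$. The bound persists if unit capacity limits are added.
\item For every absolute norm on $\R^K$, the cost $\|y\|^2/2$ has $\alpha_*(\cS)\le4K$.
\item For the norm in part 1, consider online fractional packing under the constraint $\|y\|\le1$. Every randomized algorithm has ratio at least $n/10$, even if there are at most $2n^2$ requests, each for a single resource at unit valuation $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix \ref{app:norm}.
\end{proof}

In part 3 all the vectors $e_k$ have norm $1$, so the instances have width $1$ in the sense of \cite{KMS}. This rules out the polylogarithmic ratio asked for there.

Polynomial growth of this kind has precedents. Qiu \cite{Qiu} constructed lattices of dimension $4^j$ in which a Stein-type constant, which bounds the maximal constant from below, is at least $(3/2)^j\approx K^{0.292}$. Bartal, Fiat and Leonardi \cite{BFL} proved polynomial lower bounds for integral online problems on a known graph. Our exponent $1/3$ comes from a different construction, a randomly labelled tree of the kind used for tree codes \cite{Schulman}.

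\section{Extensions: The General Model}\label{sec:ext}

\subsection{Arbitrary Bundle Sets and Valuation Bounds}

Fix any finite family of nonzero bundle shapes $a^b\in\R_+^K$, $b\in\cB$, and any bounds $\overline v_b\in(0,\infty]$. At scale $\eps$, a customer receives at most one of the bundles $\eps a^b$ and values it at no more than $\eps\overline v_b$. This replaces Assumptions \ref{as:small} and \ref{as:bound}. It covers, for instance, a bound on the valuation per unit of total size. Define
\[
F_{\cB}(\zeta)=F\Big(\sum_b\zeta_ba^b\Big),\qquad\zeta\in\R_+^{\cB}.
\]

\begin{theorem}\label{thm:general}
Under Assumption \ref{as:cost}, the optimal competitive ratio of the general model as $\eps\to0$ is $D(F_{\cB},\overline v)$. When it is finite, it is attained by posting one price for each bundle.
\end{theorem}
\begin{proof}
Regard each shape $b$ as a resource. The cost $F_{\cB}$ satisfies Assumption \ref{as:cost}, with $\rho/\|\sum_ba^b\|_\infty$ in place of $\rho$. The general model is then exactly the basic model with setup $(F_{\cB},\overline v)$ whose only nonempty bundles are the vectors $\eps e_b$. Apply Theorem \ref{thm:main}.
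\end{proof}

The cost $F_{\cB}$ is usually non-separable even when $F$ is separable, so this reduction needs the full generality of Theorem \ref{thm:main}.

\subsection{Multiple Time Slots}

In the multi-period model of \cite{Tan}, a customer holds resources over a set of time slots. Each slot has its own cost and capacity, and the valuation is bounded per unit and per slot. This is a case of Theorem \ref{thm:general}, which therefore gives its optimal ratio. Theorem 6 of \cite{Tan} states a ratio that does not depend on the durations. The next result shows that this cannot hold as stated. For zero supply cost, a logarithmic dependence on the durations is known from \cite{Sun}.

\begin{proposition}\label{prop:slots}
Consider one resource over $2^J$ slots, with cost $f$ and capacity $1$ in each slot. Customers request intervals of slots, with valuation at most $P$ per unit and per slot, where $f(1)<P<\infty$. Then
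\[
\Big(1+\frac J2\Big)\Big(1-\frac{f(1)}P\Big)\ \le\ \alpha_*\ \le\ H(f,2^JP).
\]
\end{proposition}
\begin{proof}
For the upper bound, treat the slots as resources. Assumption \ref{as:bound} holds with $\pb_k=2^JP$, so Corollary \ref{cor:hardy} applies.

For the lower bound, keep only the intervals $\{1,\dots,2^j\}$ with $0\le j\le J$. Their valuation bounds are $\overline v_j=2^jP$. Let $G_{\cB}$ be the conjugate of $F_{\cB}$. Let $X_0=1$, and in each of $J$ steps let $X$ double or drop to $0$ with equal probability. Put $M_t=PX_t\one$.

All the intervals use slot $1$, so $G_{\cB}(M_J)\le PX_J$, and hence $\E\,G_{\cB}(M_J)\le P$. If $X^*=2^j$, then selling one unit of interval $j$ shows that $G_{\cB}(M^*\wedge\overline v)\ge X^*(P-f(1))$. Since $\E X^*=1+J/2$, Theorem \ref{thm:general} gives the claim.
\end{proof}

\section{Conclusion}

For every convex supply cost, the optimal competitive ratio of an online combinatorial auction is the Doob constant of the conjugate cost, and deterministic posted prices attain it. Two questions remain open. First, $\PPM$ is defined through a supremum over martingales, and we do not claim that it can be computed efficiently for a general cost. Second, although \eqref{eq:lattice} is exact for each norm, we have not determined its largest value in dimension $K$. For $s=2$ we show only that this value lies between a constant times $K^{2/3}$ and $4K$.

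\appendix

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

\subsection{Properties of the Potential}

\begin{lemma}\label{lem:basic}
The function $\Phi(\cdot,p)$ is convex, nondecreasing and lower semicontinuous. Both $V$ and $\Phi$ are nondecreasing in $p$. Moreover,
\begin{equation}\label{eq:major}
\Phi(z,p)\ge F(z)+G(p)/\alpha .
\end{equation}
If \eqref{eq:doob} holds, then $\Phi(0,0)=0$.
\end{lemma}
\begin{proof}
Each $V(M;\cdot,p)$ is either affine with slope $M_0\ge0$ or identically $+\infty$. This gives the first claim, and the second follows from the monotonicity of $G$.

The function $y\mapsto F(y\vee0)$ on $\R^K$ is convex and lower semicontinuous. Its conjugate equals $G$ on $\R_+^K$ and $\infty$ elsewhere. By the Fenchel--Moreau theorem, $F(z)=\sup_{m\ge0}\{m\cdot z-G(m)\}$ for $z\ge0$. Taking constant martingales in \eqref{eq:Phi} now gives \eqref{eq:major}. Finally, \eqref{eq:doob} says that $\Phi(0,0)\le0$, and \eqref{eq:major} gives the reverse inequality.
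\end{proof}

We will mix martingales. Given $M^i\in\cM$ and probabilities $\lambda_i$, the \emph{mixture} starts at $m=\sum_i\lambda_iM_0^i$, moves to $M_0^i$ with probability $\lambda_i$, and then follows $M^i$. Shorter martingales are padded with constant steps. The mixture belongs to $\cM$, and on branch $i$ its running maximum is $m\vee(M^i)^*$. Therefore
\begin{equation}\label{eq:mix}
\Phi(z,p)\ \ge\ \sum_i\lambda_i\,V\big(M^i;z,\ p\vee(m\wedge\pb)\big).
\end{equation}

When $\Phi(z,p)<\infty$, write $\partial_k\Phi(z,p)\in[0,\infty]$ for the right derivative of $\Phi(\cdot,p)$ at $z$ in direction $e_k$.

\begin{lemma}[Raising a price]\label{lem:raise}
Suppose that $\Phi(z,p)<\infty$. Let $a$ be finite, with $0\le a\le\min\{\pb_k,\partial_k\Phi(z,p)\}$. Then $\Phi(z,p\vee ae_k)=\Phi(z,p)$.
\end{lemma}
\begin{proof}
Write $\Phi_0=\Phi(z,p)$, and assume $a>0$. By monotonicity it suffices to show that $V(M';z,p\vee ae_k)\le\Phi_0$ for every $M'\in\cM$. Fix $M'$, and take $\theta\in(0,1)$ with $h:=\theta^2<a$.

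By convexity, $\Phi(z+he_k,p)\ge\Phi_0+ah$. So some $M\in\cM$ has $V(M;z+he_k,p)\ge\Phi_0+ah-h^2$. Let $\mu$ be the $k$-th coordinate of $M_0$. Then
\[
\Phi_0\ \ge\ V(M;z,p)\ =\ V(M;z+he_k,p)-h\mu\ \ge\ \Phi_0+h(a-h-\mu).
\]
It follows that $\mu\ge a-h>0$ and $V(M;z,p)\ge\Phi_0-h\mu$. Choose also $M''\in\cM$ with $V(M'';z,p)\ge\Phi_0-h$.

Put $a_\theta=(1-\theta)(a-h)$ and $\lambda=a_\theta/\mu$, so that $\lambda\le1-\theta$. Mix $M'$, $M$ and $M''$ with probabilities $\theta$, $\lambda$ and $1-\theta-\lambda$. The $k$-th coordinate of the starting point is at least $\lambda\mu=a_\theta$, and $a_\theta\le\pb_k$. By \eqref{eq:mix} and the monotonicity of $V$ in $p$,
\begin{align*}
\Phi_0&\ge\theta\,V(M';z,p\vee a_\theta e_k)+\lambda(\Phi_0-h\mu)+(1-\theta-\lambda)(\Phi_0-h)\\
&\ge\theta\,V(M';z,p\vee a_\theta e_k)+(1-\theta)\Phi_0-h(a+1).
\end{align*}
Since $h=\theta^2$, this gives $V(M';z,p\vee a_\theta e_k)\le\Phi_0+\theta(a+1)$. Let $\theta\to0$. Then $a_\theta\to a$, and the claim follows because $G$ is lower semicontinuous and the expectation in \eqref{eq:V} is a finite sum.
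\end{proof}

The next lemma is needed only for unbounded valuations.

\begin{lemma}\label{lem:finite}
If $\pb_k=\infty$ and $\Phi(z,p)<\infty$, then $\psi(t)=\Phi(z+te_k,p)$ is finite for all $t\ge0$.
\end{lemma}
\begin{proof}
The set $I=\{t\ge0:\psi(t)<\infty\}$ is an interval containing $0$. Take $t\in I$ and a finite $a\in[0,\psi'_+(t)]$. By \eqref{eq:major} and Lemma \ref{lem:raise},
\[
\rho a-F(\rho\one)\ \le\ G(ae_k)\ \le\ \alpha\,\Phi(z+te_k,\,p\vee ae_k)\ =\ \alpha\psi(t).
\]
Hence $\psi'_+(t)\le(\alpha\psi(t)+F(\rho\one))/\rho$ on $I$. In particular the right derivative is finite, so $I$ has no largest element. By Gr\"onwall's inequality, $\psi$ is bounded on bounded subsets of $I$. Lower semicontinuity then shows that $I$ is closed. Thus $I=[0,\infty)$.
\end{proof}

\subsection{Sufficiency}

Assume \eqref{eq:doob}, and recall that $\delta=\eps/\rho\le1/(2\alpha)$. Initially $\Phi(z,p)=0$.

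(\textbf{One update}) Consider an update for resource $k$ from a state $(z,p)$ with $\Phi(z,p)<\infty$, and let $(z',p')$ be the new state. Put $a=\min\{\pb_k,\psi'_+(t)\}$.

If $\pb_k<\infty$, the maximizer $t$ exists by lower semicontinuity, and comparison with $0$ gives $\psi(t)-\psi(0)\le\pb_kt$. If $\pb_k=\infty$, then $\psi(t)$ and $\psi'_+(t)$ are finite by Lemma \ref{lem:finite}. In both cases $\psi(t)$ and $a$ are finite, and by convexity $\psi(t)-\psi(0)\le ta\le tp'_k$. Lemma \ref{lem:raise}, applied at $(z',p)$, gives $\Phi(z',p')=\psi(t)$. Hence the potential stays finite, the mechanism is well defined, and
\[
\Phi(z',p')-\Phi(z,p)\le tp'_k .
\]
The customer paid $p_kr_k$ for this resource. Since $(1-\delta)t\le r_k\le\eps$,
\begin{equation}\label{eq:step}
p_kr_k=p'_kr_k-(p'_k-p_k)r_k\ \ge\ (1-\delta)\big(\Phi(z',p')-\Phi(z,p)\big)-\eps(p'_k-p_k).
\end{equation}

(\textbf{Revenue}) From now on, $(z,p)$ is the state after the last customer, $y$ is the total amount sold, and $R$ is the total revenue. Sum \eqref{eq:step} over all updates. Then use \eqref{eq:major} and the inequality $\eps\one\cdot p=\delta\,(\rho\one\cdot p)\le\delta(G(p)+F(\rho\one))$. This gives
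\begin{equation}\label{eq:revenue}
R\ \ge\ (1-\delta)\Phi(z,p)-\eps\one\cdot p\ \ge\ (1-\delta)F(z)+\Big(\frac{1-\delta}\alpha-\delta\Big)G(p)-\delta F(\rho\one).
\end{equation}
Here $F(z)$ and $G(p)$ are finite by \eqref{eq:major}.

(\textbf{Cost and feasibility}) In an update with $t=q$, the amount sold is $r_k=(1-\delta)t$. In an update with $t<q$, the maximality of $t$ gives $\psi'_+(t)\ge\pb_k$, so resource $k$ is withdrawn from all later customers. The second case therefore occurs at most once for each resource, and it adds at most $\eps$ to $y_k$. Thus $y\le(1-\delta)z+\delta\rho\one$, and
\begin{equation}\label{eq:cost}
F(y)\le(1-\delta)F(z)+\delta F(\rho\one)<\infty .
\end{equation}
In particular the allocation is feasible.

(\textbf{Offline optimum}) Let $u_n\ge0$ be the utility of customer $n$, and let $U=\sum_nu_n$. We claim that $v_n^b-p\cdot r^b\le u_n$ for all $n$ and $b$. If $b$ was on offer to customer $n$, this holds because prices never decrease. Otherwise $b$ uses a resource $k$ with $p_k=\pb_k$, and $v_n^b-p\cdot r^b\le0$ by Assumption \ref{as:bound}. So any fractional allocation $x$, with total utilization $\hat y$, has welfare
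\begin{equation}\label{eq:dual}
\sum_{n,b}x_n^b\,(v_n^b-p\cdot r^b)+p\cdot\hat y-F(\hat y)\ \le\ U+G(p).
\end{equation}

Finally, $\Won=U+R-F(y)$. By \eqref{eq:revenue} and \eqref{eq:cost},
\[
\Won\ \ge\ U+\Big(\frac1\alpha-2\delta\Big)G(p)-2\delta F(\rho\one).
\]
Since $0\le1/\alpha-2\delta\le1$, combining this with \eqref{eq:dual} proves \eqref{eq:guarantee}. \qed

\subsection{Necessity}

Let $M\in\cM$ violate \eqref{eq:doob}, and put $X=M^*\wedge\pb$. By the definition of $G$, there is a random vector $\hat Y\ge0$ on the same finite probability space, with $F(\hat Y)<\infty$, such that
\[
2\gamma:=\frac1\alpha\,\E\big[X\cdot\hat Y-F(\hat Y)\big]-\E\,G(M_T)>0 .
\]
Let $L\ge1$ bound all coordinates of $M$ and $\hat Y$. Take $\eps\le\eps_0:=\min\{1,\gamma/(KL)\}$ and $Q=\lceil L/\eps\rceil$.

We build a random instance with rounds $t=0,\dots,T$. In round $t$, for each $k$, there arrive $Q$ customers who value the bundle $\eps e_k$ at $\eps\min\{M_{t,k},\pb_k\}$ and every other bundle at $0$. Assumption \ref{as:bound} holds, and $\Wopt\le\Lambda:=(T+1)KL(L+1)$.

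(\textbf{Offline}) For each $k$, serve $\lfloor\hat Y_k/\eps\rfloor$ customers from a round in which $M_{t,k}$ is largest. Since $F$ is nondecreasing,
\[
\Wopt\ \ge\ X\cdot\hat Y-F(\hat Y)-\eps KL\ \ge\ X\cdot\hat Y-F(\hat Y)-\gamma .
\]

(\textbf{Online}) Let $Y_t$ be the resource vector that an online algorithm allocates in round $t$, possibly fractionally, and let $Y=\sum_tY_t$. The valuation collected in round $t$ is at most $M_t\cdot Y_t$. The vector $Y_t$ is bounded. It depends only on $M_0,\dots,M_t$ and on the algorithm's random seed, which is independent of $M$. Hence $\E[M_t\cdot Y_t]=\E[M_T\cdot Y_t]$, and
\begin{equation}\label{eq:online}
\E\,\Won\ \le\ \E\big[M_T\cdot Y-F(Y)\big]\ \le\ \E\,G(M_T).
\end{equation}

Together these bounds give $\E[\Wopt/\alpha-\Won]\ge2\gamma-\gamma/\alpha\ge\gamma$. Some realization of $M$ is therefore an instance with the required property.

Because $\gamma$ and $\Lambda$ do not depend on $\eps$, no ratio $\alpha<D(\cS)$ is achievable. By sufficiency, $D(\cS)$ is achievable when it is finite. This completes the proof of Theorem \ref{thm:main}. \qed

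\section{Proof of Corollary \ref{cor:frac}}\label{app:frac}

For the lower bound, use the instances of the necessity proof with the given multiples of the $e_k$ as bundles, and with enough customers in each round. The offline solution now needs no rounding, and \eqref{eq:online} is unchanged.

For the upper bound, let $\alpha=D(\cS)$. For each large integer $j$, replace every customer by $j$ copies with bundles $r^b/j$ and valuations $v_n^b/j$. This leaves the fractional optimum unchanged. Run $\PPM$ on the copies, and give customer $n$ the average $x_n^{(j)}$ of the choices of her copies. The sufficiency proof did not use the bundles $\eps e_k$. So by \eqref{eq:guarantee}, the welfare is at least $\Wopt/\alpha-o(1)$ as $j\to\infty$.

Each $x_n^{(j)}$ lies in a compact simplex and depends only on the first $n$ customers. Fix a free ultrafilter on the integers, and let $x_n$ be the limit of $x_n^{(j)}$ along it. This defines a deterministic online algorithm. Since $F$ is lower semicontinuous, its welfare is at least $\Wopt/\alpha$. \qed

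\section{Proof of Corollary \ref{cor:hardy}}\label{app:hardy}

For a separable cost, $G(m)=\sum_kg_k(m_k)$ with $g_k(0)=0$. Inequality \eqref{eq:doob} therefore holds if and only if it holds for each coordinate. It remains to show that $D(f,P)=H(f,P)$ for one resource. We use the classical comparison between martingale maxima and Hardy averages \cite{BD,DG}, and give the details.

(\textbf{$D\le H$}) Let $M\in\cM$, and let $h$ be the nonincreasing rearrangement of $M_T$ on $(0,1]$. Suppose that $u=\Pr(M^*\ge\lambda)>0$. By Doob's inequality,
\[
\lambda u\le\E[M_T;\,M^*\ge\lambda]\le\int_0^uh ,
\]
so $\bar h\ge\lambda$ on $(0,u]$. Hence $M^*$ is stochastically dominated by $\bar h$, and $\E\,g(M^*\wedge P)\le\int g(\bar h\wedge P)$.

Let $u_0=\sup\{u:\bar h(u)\ge P\}$, with $u_0=0$ if this set is empty. Let $h_1$ equal $P$ on $(0,u_0]$ and $h$ elsewhere. Then $h_1$ is a nonincreasing step function with values in $[0,P]$, and $\bar h_1=\bar h\wedge P$. By Jensen's inequality on $(0,u_0]$, we have $\int g(h_1)\le\int g(h)=\E\,g(M_T)$. So \eqref{eq:hardy} for $h_1$ implies \eqref{eq:doob} for $M$.

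(\textbf{$H\le D$}) Let $h$ be as in \eqref{eq:hardy}, with $\int g(h)<\infty$. Take a partition $0=u_0<\dots<u_T=1$ that refines its steps, and let $\xi$ be uniform on $(0,1]$. At time $t=1,\dots,T$, reveal whether $\xi\in(u_{T-t},u_{T-t+1}]$. Let $M_t$ be the conditional expectation of $h(\xi)$ at time $t$.

Then $M\le P$ and $M_T=h(\xi)$. On the event $\xi\in(u_{j-1},u_j]$ we have $M^*\ge M_{T-j}=\bar h(u_j)$. So \eqref{eq:doob} gives
\[
\sum_j(u_j-u_{j-1})\,g\big(\bar h(u_j)\big)\le\alpha\int_0^1g(h).
\]
The function $g\circ\bar h$ is bounded and monotone, so refining the partition yields \eqref{eq:hardy}. \qed

\section{Proof of Theorem \ref{thm:norm}}\label{app:norm}

(\textbf{Construction}) Index $n^3$ of the resources by triples $(t,j,c)\in\{1,\dots,n\}^3$. Take a complete binary tree of depth $n$. Give each non-root node $w$ labels $\ell(w,1),\dots,\ell(w,n)\in\{1,\dots,n\}$. For a node $w$ of depth $t$, put
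\[
B(w)=\sum_{j=1}^ne_{(t,j,\ell(w,j))}.
\]
For a leaf $\omega$, let $\omega_t$ be its ancestor of depth $t$, and let $\omega_t^\circ$ be the sibling of $\omega_t$. Define
\[
S(\omega)=\sum_{t=1}^nB(\omega_t),\qquad R(\omega)=\sum_{t=1}^nB(\omega_t^\circ).
\]
Both are $0/1$ vectors with $n^2$ ones. We claim that the labels can be chosen so that
\begin{equation}\label{eq:code}
R(\omega)\cdot S(\omega')\le5n\qquad\text{for all leaves }\omega,\omega'.
\end{equation}

Choose the labels independently and uniformly, and fix $\omega$ and $\omega'$. We have $\omega_t^\circ=\omega'_t$ for at most one $t$, namely the first depth at which the two paths differ. That depth contributes $n$ to the inner product. The other depths contribute a sum $Z$ of at most $n^2$ independent Bernoulli variables of mean $1/n$. Thus $\E\,e^Z\le e^{(e-1)n}$, and
\[
\Pr(Z\ge4n)\le e^{-(5-e)n}<4^{-n}.
\]
A union bound over the $4^n$ pairs of leaves proves the claim.

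Fix such labels. Let $\|\cdot\|$ be the absolute norm whose dual is
\[
\|m\|_*=\max\Big\{\|m\|_\infty,\ \max_\omega\frac{R(\omega)\cdot|m|}{5n}\Big\}.
\]
Let $\omega$ be a uniformly random leaf, and put $M_t=\E[S(\omega)\mid\omega_t]$. By \eqref{eq:code}, $\|M_n\|_*=1$. The coordinates of $M_{t-1}$ with first index $t$ form the vector $\frac12\big(B(\omega_t)+B(\omega_t^\circ)\big)$. Hence $M^*\ge R(\omega)/2$, and
\[
\|M^*\|_*\ge\frac{n^2/2}{5n}=\frac n{10}.
\]

(\textbf{Part 1}) The bound follows from \eqref{eq:lattice}. Unit capacities do not change $G(m)$ for small $m$, because the maximizing $y$ has norm $\|m\|_*^{1/(s-1)}$. So a small multiple of $M$ gives the same bound when capacities are present.

(\textbf{Part 2}) By John's theorem, the ellipsoid $\mathcal E$ of largest volume in the unit ball of $\|\cdot\|_*$ is unique, and that ball lies in $\sqrt K\,\mathcal E$. By uniqueness, $\mathcal E$ is invariant under sign changes. Hence there are weights $w_k>0$ with
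\[
\|m\|_*^2\le\sum_kw_km_k^2\le K\|m\|_*^2 .
\]
Doob's $L^2$ inequality, applied to each coordinate, gives
\[
\E\|M^*\|_*^2\le\sum_kw_k\,\E(M_k^*)^2\le4\sum_kw_k\,\E M_{T,k}^2\le4K\,\E\|M_T\|_*^2
\]
for every $M\in\cM$. Now apply \eqref{eq:lattice}.

(\textbf{Part 3}) Use the random leaf $\omega$ and the martingale $M$ of the construction. In round $t=1,\dots,n$, present one request for each resource in the support of $B(\omega_t)+B(\omega_t^\circ)$, in the order of the indices. Each request accepts any amount at unit valuation $1$. The requests up to round $t$ are determined by $\omega_{t-1}$, and $M_{t-1}\ge1/2$ on the resources requested in round $t$.

Let $Y_t$ be the allocation of an online algorithm in round $t$, and let $Y=\sum_tY_t$, so that $\|Y\|\le1$. As in \eqref{eq:online}, its expected value is at most
\[
2\sum_t\E[M_{t-1}\cdot Y_t]=2\,\E[M_n\cdot Y]\le2 .
\]
Offline, the vector $R(\omega)/(5n)$ has norm at most $1$, uses only requested resources, and has value $n/5$. The ratio is therefore at least $n/10$. \qed

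\end{document}
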